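# A geometric characterization of $L^p$ solvability of the Dirichlet problem for the heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be an open set in space-time with time-backwards Ahlfors regular boundary. We give a necessary and sufficient geometric condition for caloric measure to be weak-$A_\infty$, equivalently, for the $L^p$ Dirichlet problem to be solvable for some $p<\infty$. If $\Omega$ has interior corkscrews, the condition is parabolic uniform rectifiability together with a time-directed weak local John condition. This is the parabolic counterpart of the theorem of Azzam, Hofmann, Martell, Mourgoglou and Tolsa. More generally, for each pole we identify geometrically the set where the Poisson kernel is positive.

## 1. Introduction

Let $n\ge2$ and $d=n+1$. Points of space-time are written $X=(\xi,t)\in\mathbb R^n\times\mathbb R$, and $t(X)$ is the time coordinate. Distances, balls and the Hausdorff measure $\mathcal H^d$ refer to $\|(\xi,t)\|=\max(|\xi|,|t|^{1/2})$. *Affine functions* depend on $\xi$ only, and a *plane* is the zero set of a nonconstant affine function. A closed set is *ADR* if its intersection with each ball of radius $r$ centered on it has $\mathcal H^d$ measure comparable to $r^d$.

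Throughout, $\Omega$ is open, $\Sigma=\partial\Omega\ne\emptyset$, $\sigma=\mathcal H^d|_\Sigma$ and $\delta=\operatorname{dist}(\cdot,\Sigma)$. Our only standing assumption is the time-backwards ADR condition of Genschaw and Hofmann [GH], in its global form:
$$\sigma(B(x,r))\le Mr^d,\qquad \sigma\big(B(x,r)\cap\{t<t(x)\}\big)\ge M^{-1}r^d\qquad(x\in\Sigma,\ r>0).\tag{1.1}$$

Let $\omega^X$ be caloric measure, and let $k^X$ be the density of its absolutely continuous part with respect to $\sigma$. Caloric measure is *weak-$A_\infty$* if there are $q>1$ and $C$ such that, for every ball $B$ centered on $\Sigma$ and every $X\in\Omega\setminus4B$, we have $\omega^X\ll\sigma$ on $B$ and
$$\Big(\frac1{\sigma(B)}\int_B(k^X)^q\,d\sigma\Big)^{1/q}\le C\,\frac{\omega^X(2B)}{\sigma(B)}.$$

**Flatness.** For $y\in\Sigma$ put
$$\beta(y,r)^2=\inf_{P\text{ a plane}}r^{-d-2}\int_{B(y,r)}\operatorname{dist}(\cdot,P)^2\,d\sigma,\qquad J(y,r)=\int_0^r\beta(y,\rho)^2\,\frac{d\rho}{\rho}.$$
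An ADR set is *parabolic uniformly rectifiable* (UR) if $\int_{B(x,r)}J(y,r)\,d\sigma(y)\le Cr^d$ for all balls centered on it [HLN].

**Accessibility.** A *curve* is a continuous map $\gamma$ from an interval to space-time with $t(\gamma(s))=s$. For $X\in\Omega$ and $N\ge1$, let $\mathrm{Acc}_N(X)$ be the set of $y\in\Sigma$ with $t(y)<t(X)$ that are joined to $X$ by a curve satisfying
$$\|\gamma(s)-\gamma(s')\|\le N|s-s'|^{1/2},\qquad\delta(\gamma(s))\ge N^{-1}(s-t(y))^{1/2}.\tag{1.2}$$
This is a compact subset of $\overline B(X,N^2\delta(X))$. Put
$$\mathrm{Acc}^*_N(X)=\{y\in\mathrm{Acc}_N(X):J(y,\delta(X))\le N\}.$$

We say that $\Omega$ has *interior corkscrews* if $\Omega\cap B(x,r)$ contains a ball of radius $cr$ for all $x\in\Sigma$ and $r>0$.

**Theorem 1.** *Under (1.1), the following are equivalent.*

(a) *Caloric measure is weak-$A_\infty$.*

(b) *For some $p<\infty$, the $L^p$ Dirichlet problem for the heat equation is solvable, with the nontangential maximal estimate of [GH].*

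(c) *There are $N$ and $\theta>0$ such that $\sigma(\mathrm{Acc}_N^*(X))\ge\theta\,\delta(X)^d$ for all $X\in\Omega$.*

*If $\Omega$ has interior corkscrews, they are also equivalent to:*

(d) *$\Sigma$ is UR, and there are $N$ and $\theta>0$ such that $\sigma(\mathrm{Acc}_N(X))\ge\theta\,\delta(X)^d$ for all $X\in\Omega$.*

Theorem 1 follows from a result for a single pole, which assumes nothing about caloric measure.

**Theorem 2.** *Assume (1.1). Let $X\in\Omega$, $\eta>0$ and $K_\lambda=\{k^X\ge\lambda\,\delta(X)^{-d}\}$.*

(i) *For each $\lambda>0$ there is $N=N(n,M,\lambda,\eta)$ with $\sigma(K_\lambda\setminus\mathrm{Acc}_N^*(X))\le\eta\,\delta(X)^d$.*

(ii) *For each $N$ there is $\lambda=\lambda(n,M,N,\eta)>0$ with $\sigma(\mathrm{Acc}_N^*(X)\setminus K_\lambda)\le\eta\,\delta(X)^d$.*

*In particular, for $\sigma$-almost every $y$,*
$$k^X(y)>0\iff J(y,1)<\infty\ \text{ and }\ y\in\textstyle\bigcup_N\mathrm{Acc}_N(X).$$

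### Previous results

For the Laplacian, in open sets with interior corkscrews and ADR boundary, the analogue of (a)⇔(d) is the main theorem of [AHMMT]. For the heat equation the following was known.

- The equivalence (a)⇔(b) is due to [GH].
- Above a Lip(1,1/2) graph, caloric measure can be singular [KW]. In such domains (a) holds if the graph is UR [LM], and only then [BHMN1].
- Beyond graphs, UR is sufficient when combined with two-sided corkscrew conditions [NS, GH, B3]. These conditions are not necessary.
- UR is necessary if $\Omega$ has interior corkscrews and $\Sigma$ is ADR both forwards and backwards in time [BHMN2]. See [BHHW] for the related characterization of UR by Carleson measure estimates.
- For graphs, $\sigma\ll\omega$ if and only if $J<\infty$ almost everywhere [BEFS]. That paper asks for extensions beyond graphs.

To my knowledge, no geometric characterization of (a) was known outside the graph case. The new assertions are the necessity of accessibility, the sufficiency of (d), the characterization (c) without corkscrews or forward thickness, and Theorem 2. We do not use the theorems of [BHMN1, BHMN2], and we obtain a new proof of them.

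### Method

There are two main new arguments. In §3, conservation of flux along the trajectories of the divergence-free field $(\nabla G,G)$, where $G$ is the Green function, shows that linear approximations of $G$ persist over many scales. In §5, the curves (1.2) are built from Brownian paths, which rarely pass through a small hole in $\Sigma$ and then travel far. This replaces the Alt–Caffarelli–Friedman argument of [AHMMT]. Sufficiency is proved in §6.

## 2. Tools

All constants may depend on $n$ and $M$. By scaling, in §§3–6 we fix $X\in\Omega$ with $\delta(X)=1$, and we write $\omega=\omega^X$.

**Results of [GH].** We use (a)⇔(b), the Bourgain-type estimate (2.1) below, and the following criterion, which is the main theorem of [GH].

> Condition (a) holds if there are $K\ge2$ and $\theta,c>0$ such that, for all $Y\in\Omega$, every Borel set $E\subset\Delta:=\Sigma\cap B(Y,K\delta(Y))$ with $\sigma(E)\ge(1-\theta)\sigma(\Delta)$ satisfies $\omega^Y(E)\ge c$.

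In [GH] surface measure is defined by time slices. The proofs use only (1.1), and we apply them with $\mathcal H^d$, as is done in [BHMN2].

**Brownian motion.** Under $\mathbb P^Y$, where $Y=(\xi,t)\in\Omega$, let $Z_s=(\xi+\sqrt2\,W_s,\,t-s)$ with $W$ a standard Brownian motion. Let $\tau$ be the hitting time of $\Sigma$. Then $\omega^Y$ is the law of $Z_\tau$. By [GH, Appendices A and B], the path hits $\Sigma$ before leaving $B(Y,C\delta(Y))$ with probability at least $c$. Iterating with the strong Markov property gives $\alpha>0$ with
$$\mathbb P^Y\big(\operatorname{diam}Z[0,\tau]\ge A\delta(Y)\big)\le CA^{-\alpha}.\tag{2.1}$$
Consequently, for $y\in\Sigma$,
$$\mathbb P^X\big(Z[0,\tau]\text{ meets }\overline B(y,\rho)\big)\le2\,\omega(B(y,C\rho)).\tag{2.2}$$

**Harnack's inequality.** Let $u\ge0$ be caloric off $\Sigma$. If a curve $\gamma$ on $[a,b]$ has Hölder-$\frac12$ constant at most $K$, and $\delta\circ\gamma\ge(b-a)^{1/2}/K$, then
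$$u(\gamma(a))\le C_K\,u(\gamma(b)).\tag{2.3}$$

**Cubes.** An ADR set has nested partitions into dyadic cubes $Q$ of side $\ell(Q)\in2^{\mathbb Z}$. Each has diameter at most $\ell(Q)$ and contains the part of the set lying in a ball $B(x_Q,c_0\ell(Q))$, where $x_Q\in Q$ and $c_0\le1$. There are boundedly many such systems with the property that every surface ball lies in a cube of comparable size from one of them [HK].

The *mass* of a family of cubes is $\sum\ell(Q)^d$. A *tree* $S$ is a family of subcubes of a top cube $Q_S\in S$ which contains every cube lying between one of its members and $Q_S$.

**Regular graphs.** After a rotation in space, write $\pi(\xi',\xi_n,t)=(\xi',t)$. The graph $\{\xi_n=\psi(\xi',t)\}$ is *$(a,b)$-regular* if $\psi$ is $a$-Lipschitz in the parabolic metric and $D_t^{1/2}\psi$ has parabolic BMO norm at most $b$. We use two known theorems.

> **Bilateral corona decomposition** ([B1]; see [B2, Lemma 2.14]). Let $\Sigma'$ be UR and let $\varepsilon>0$ be small. Its cubes split into bad cubes and trees. The bad cubes and tops contained in any cube $R$ have mass at most $C_\varepsilon\ell(R)^d$. Each tree $S$ has an $(\varepsilon,b)$-regular graph $\Gamma_S$ such that, for $Q\in S$, every point of $(\Sigma'\cup\Gamma_S)\cap B(x_Q,\ell(Q)/\varepsilon)$ is within $\varepsilon\ell(Q)$ of both $\Sigma'$ and $\Gamma_S$. The constants depend only on $n$, $\varepsilon$ and the UR constants.

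> **Lewis–Murray theorem** [LM]. Caloric measure of the region $V$ above a $(3,b)$-regular graph is $A_\infty$. In particular, for each $K$ there is $c=c(n,b,K)>0$ such that $\omega_V^Y(E)\ge c$ whenever $Y\in V$, $\operatorname{dist}(Y,\partial V)\ge r$, $E\subset\partial V\cap B(Y,Kr)\cap\{t\le t(Y)-r^2\}$ and $|\pi E|\ge r^d/K$.

**Lemma 3.** *Let $\Sigma_1,\Sigma_2$ be ADR and let $E$ be closed. Consider the cubes $Q$ of $\Sigma_2$ of side at most $1$ that meet $E$ and lie in a fixed ball of radius $N$. Those for which some $z_Q\in\Sigma_1\cap B(x_Q,A\ell(Q))$ has $\operatorname{dist}(z_Q,E)\ge\ell(Q)/A$ have mass bounded in terms of $A$, $N$ and the ADR constants.*

*Proof.* On $B(z_Q,\ell(Q)/2A)$ the distance to $E$ is comparable to $\ell(Q)$. These balls therefore have bounded overlap. They lie in a ball of bounded radius, and each meets $\Sigma_1$ in measure $\gtrsim\ell(Q)^d$. ∎

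## 3. Density bounds imply flatness

**Proposition 4.** *Let $\Lambda\ge1$, and let $F\subset\Sigma\cap\overline B(X,\Lambda)$ be compact, with*
$$\Lambda^{-1}\rho^d\le\omega(B(y,\rho))\le\Lambda\rho^d\qquad(y\in F,\ 0<\rho\le1).$$
*Then $\int_FJ(y,1)\,d\sigma(y)\le C(\Lambda)$.*

Deducing flatness from near-linearity of the Green function follows [LV, HLMN], and the integration by parts in Step 1 is modeled on [BHMN1].

*Proof.* Constants may depend on $\Lambda$. Let $G$ be the Green function with pole $X$, extended by zero off $\Omega$. It is the density of the expected occupation measure of $Z[0,\tau]$, so Dynkin's formula gives $(\Delta+\partial_t)G=\omega$ away from $X$.

For $y\in F$ and $\rho\le1/4$, (2.2) gives
$$\int_{B(y,2\rho)}G\lesssim\rho^2\omega(B(y,C\rho))\lesssim\rho^{d+2}.$$
Since $G$ is a subsolution of the adjoint equation there, the mean value inequality yields
$$G\le C\operatorname{dist}(\cdot,F)\quad\text{where }\operatorname{dist}(\cdot,F)<1/4.\tag{3.1}$$

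Fix a dyadic system on $\Sigma$. Let $\mathcal T$ be the family of cubes of side at most $1$ that meet $F$.

**Step 1: a square function estimate.** Let $A\ge10$. For $Q\in\mathcal T$ with $\ell=\ell(Q)\le1/(100A)$, put
$$U_Q=B(x_Q,A\ell)\cap\{\delta>\ell/A\},\qquad a(Q)^2=\ell^{-d}\int_{U_Q}G|\nabla^2G|^2 .$$
We claim that
$$\sum a(Q)^2\ell(Q)^d\le C_A.\tag{3.2}$$

For small $\ell_*>0$, let $D=\operatorname{dist}(\cdot,F)+\ell_*$ and
$$U=\{D\le3A^2\delta,\ D\le\tfrac1{20}\},\qquad U^*=\{D\le6A^2\delta,\ D\le\tfrac1{10}\}.$$
The sets $U_Q$ with $\ell(Q)\ge\ell_*$ lie in $U$ and have bounded overlap. A Whitney partition of unity gives a smooth $\Psi$ with $1_U\le\Psi\le1_{U^*}$ and $\delta|\nabla\Psi|+\delta^2|\Psi_t|\le C$. By (3.1) and interior estimates, $G/\delta+|\nabla G|+\delta|\nabla^2G|\le C_A$ on $U^*$.

Where $G_t=-\Delta G$, differentiation gives the identity
$$2G|\nabla^2G|^2+4GG_t^2=\operatorname{div}\big(G\nabla|\nabla G|^2-|\nabla G|^2\nabla G-4GG_t\nabla G\big)+3\,\partial_t\big(G|\nabla G|^2\big).$$
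Integrating it against $\Psi$ gives $\int_UG|\nabla^2G|^2\le C_A\int_{U^*\setminus U}\delta^{-1}$.

The part of the last integral where $D>1/20$ is at most $C_A$. At any other $Y\in U^*\setminus U$ we have $D(Y)>3\delta(Y)$, so $D(z)\approx_A\delta(Y)$ for all $z\in\Sigma\cap B(Y,2\delta(Y))$. By ADR and Fubini's theorem, this part is at most
$$C_A\int_{\Sigma\cap\{D\le1\}}D(z)^{-d-1}\,|B(z,C_AD(z))|\,d\sigma(z)\le C_A.$$
Letting $\ell_*\to0$ proves (3.2).

Call $Q$ *good* if $Q\in\mathcal T$, $\ell(Q)\le1/(100A)$, $a(Q)\le1/A$, and every point of $\Sigma\cap B(x_Q,A\ell(Q))$ is within $\ell(Q)/A$ of $F$. The children of cubes of $\mathcal T$ that miss $F$ are pairwise disjoint. Together with (3.2) and Lemma 3, this shows:
$$\text{the cubes of }\mathcal T\text{ and their children that are not good have mass at most }C_A.\tag{3.3}$$

**Step 2: the shape of $G$ near a good cube.** There is $\lambda_0=\lambda_0(\Lambda)>0$ with the following property. Given $\varepsilon>0$, if $A$ is large enough, then each good cube $Q$ has affine functions $L,\tilde L$ with disjoint positivity sets such that
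$$L(x_Q)=0,\qquad\lambda_0\le|\nabla L|\le\lambda_0^{-1},\qquad|\nabla\tilde L|\le\lambda_0^{-1},$$
and, on $B(x_Q,\ell(Q)/\varepsilon)$,
$$|G-L^+-\tilde L^+|\le\varepsilon\ell(Q),\qquad\Big|\delta-\frac{L'}{|\nabla L'|}\Big|\le\varepsilon\ell(Q)\ \text{ where }L'>0,\quad L'\in\{L,\tilde L\}.\tag{3.4}$$
Here $\tilde L$ may be identically zero.

Suppose not, and take counterexamples with $A_j\to\infty$. Rescale so that $x_Q=0$ and $\ell(Q)=1$, dividing $G$ by $\ell(Q)$ and $\omega$ by $\ell(Q)^d$. Along a subsequence, $\delta_j$ converges locally uniformly to the distance to a closed set $\Sigma_\infty\ni0$.

By (3.1) and goodness, $G_j\le C(\delta_j+1/A_j)$ on $B(0,A_j/3)$. So a subsequence of $G_j$ converges smoothly off $\Sigma_\infty$, and locally uniformly everywhere, to a continuous $g$ with $0\le g\le C\operatorname{dist}(\cdot,\Sigma_\infty)$.

Since $a(Q_j)\to0$, we have $\nabla^2g=0$, and hence $g_t=0$, on $\{g>0\}$. Thus on each component of $\{g>0\}$, $g$ equals an affine function $L'$. By continuity, that component is the whole half-space $\{L'>0\}$. There can be at most two disjoint half-spaces.

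The measures $\omega_j$ converge weakly to $(\Delta+\partial_t)g$. This limit is the sum of the Lebesgue measures on the planes $\{L'=0\}$, with weights $|\nabla L'|$. By goodness and the lower density bound, it gives mass at least $\rho^d/\Lambda$ to each closed ball of radius $\rho\le1$ centered on $\Sigma_\infty$. Since $g$ is smooth off $\Sigma_\infty$, it follows that $\Sigma_\infty$ is exactly the union of these planes. It also follows that some plane through $0$ has weight at least $c/\Lambda$. So (3.4) holds for large $j$, a contradiction.

**Step 3: linking consecutive scales.** We will choose $\lambda_1\in(0,\lambda_0]$ first, then $\varepsilon$, then $A$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$, for fixed $\lambda_1$.

Going from large cubes to small ones, we assign to each good $Q$ one of its two affine functions, called $L_Q$. With $h_Q=L_Q/|\nabla L_Q|$ and $\nu_Q=\nabla h_Q$, we will have
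$$|\nabla L_Q|\ge\lambda_1,\qquad|h_Q(x_Q)|\le3\ell(Q).\tag{3.5}$$
Put $Y_Q=x_Q+(5\ell(Q)\nu_Q,0)$.

A good cube $R$ is *linked* to its parent $Q$ if $Q$ is good, $|\nabla L_Q|\ge2\lambda_1$ and $|h_Q(x_R)|\le2\ell(R)$. A good cube that is not linked is a *root*. For a root we take $L_R$ to be the function $L$ of Step 2.

Suppose $R$ is linked to $Q$. On $B(Y_Q,\ell(Q))$ we have $L_Q\ge\lambda_1\ell(Q)$. By (3.4) for $Q$ and for $R$, this ball lies in the positivity set of one of the two functions of $R$. We call that function $L_R$. It differs from $L_Q$ by at most $2\varepsilon\ell(Q)$ on the ball, so
$$\nabla L_R=\nabla L_Q+o(1),\qquad h_R=h_Q+o(1)\ell(Q)\quad\text{on }B(x_Q,10\ell(Q)).\tag{3.6}$$
In particular (3.5) holds for $R$. The links partition the good cubes into trees whose tops are the roots.

**Step 4: the roots have bounded mass.** Put $c_1=c_0/5$. For good $Q$, (3.4) and interior estimates show that on $\{h_Q>c_1\ell(Q)/8\}\cap B(x_Q,10\ell(Q))$,
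$$\nabla G=|\nabla L_Q|(\nu_Q+o(1)),\qquad\frac{\nabla G}G=\frac{\nu_Q+o(1)}{h_Q},\qquad\delta=(1+o(1))h_Q.\tag{3.7}$$

Fix a dyadic number $\ell_*$ and a root $Q_0$ with $\ell(Q_0)\ge\ell_*$. Let $S$ be its tree. Call a cube $Q\in S$ with $\ell(Q)\ge\ell_*$ *terminal* in either of two cases:

- type I: $\ell(Q)=\ell_*$, or $Q$ has a child that is not good;
- type II: $|\nabla L_Q|<2\lambda_1$.

Put $\ell_k=2^{-k}\ell(Q_0)$, $r_k=c_1\ell_k$, and
$$E=\{h_{Q_0}=r_0\}\cap B(x_{Q_0},2r_0),\qquad E_Q=\{h_Q=\tfrac34c_1\ell(Q)\}\cap B(x_Q,2\ell(Q)).$$

*Claim. Every trajectory of $\dot\xi=-\nabla G/G$, $\dot t=-1$ starting at a point $Y_0\in E$ reaches $E_Q$ for some terminal $Q$, without returning to $E$.*

Say that the trajectory reaches stage $k$ at $Y_k$ if the ball $B_k=B(Y_k,3r_k)$ meets $\Sigma$, and every cube $Q$ of side $\ell_k$ meeting $B_k$ belongs to $S$ and satisfies $|h_Q(Y_k)-r_k|\le\varepsilon\ell_k$. This holds for $k=0$, because $x_{Q_0}\in B_0\subset B(x_{Q_0},c_0\ell_0)$.

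Suppose stage $k$ is reached, and let $Q$ be any of these cubes. By (3.7), $h_Q^2$ decreases along the trajectory at rate $2+o(1)$, and the spatial motion has direction $-\nu_Q+o(1)$. So there is a first point $Y_{k+1}$ at which $\delta=r_{k+1}$. It is reached after time $(\frac38+o(1))r_k^2$ and spatial distance $(\frac12+o(1))r_k$. On the way the trajectory crosses $E_Q$. Also $B_{k+1}\subset B_k$.

If one of these cubes $Q$ is terminal, we stop. Otherwise let $R$ be a cube of side $\ell_{k+1}$ meeting $B_{k+1}$. Its parent $Q$ meets $B_k$. Hence $R$ is good, $|\nabla L_Q|\ge2\lambda_1$, and
$$|h_Q(x_R)|\le\ell(R)+3r_{k+1}+h_Q(Y_{k+1})\le2\ell(R).$$
So $R$ is linked to $Q$. By (3.6), $L_R(Y_{k+1})>0$, and then (3.4) gives $|h_R(Y_{k+1})-r_{k+1}|\le\varepsilon\ell_{k+1}$. Thus stage $k+1$ is reached.

The process stops at the latest when $\ell_k=\ell_*$. The trajectory does not return to $E$, since $h_{Q_0}$ decreases until $Y_1$, and afterwards $\delta\le(1+o(1))r_1$. This proves the claim.

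These trajectories are, up to parametrization, those of the smooth space-time field $-(\nabla G,G)$. This field is divergence free, because $\Delta G+G_t=0$. By (3.7) it is transversal to $E$ and to each $E_Q$. The arcs in the claim are pairwise disjoint, and flux is conserved along them. So the flux through $E$ is at most the sum of the fluxes through the terminal sets $E_Q$. By (3.7),
$$\lambda_0\,\ell(Q_0)^d\le C(n,M)\sum_{Q\in S\text{ terminal}}|\nabla L_Q|\,\ell(Q)^d.$$

Cubes of type II have no children in $S$, so they are pairwise disjoint. They contribute at most $C(n,M)\lambda_1\ell(Q_0)^d$, and we choose $\lambda_1$ small enough to absorb this term. Then $\ell(Q_0)^d$ is at most a constant times the mass of the type I cubes of $S$.

Now sum over the roots $Q_0$. The trees are disjoint, and the cubes of $\mathcal T$ of side $\ell_*$ have bounded mass. Using (3.3) and letting $\ell_*\to0$, we conclude that the roots have bounded mass.

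**Step 5: approximating planes.** For good $Q$, let $T_Q$ be the affine function with the same value and spatial gradient as $G$ at $Y_Q$, and let $P_Q=\{T_Q=0\}$. Then $|\nabla T_Q|\ge\lambda_1/2$ and $\operatorname{dist}(x_Q,P_Q)\le C\ell(Q)$. For any other cube, let $P_Q$ be a plane through $x_Q$.

Suppose $R$ is linked to $Q$, and put $\ell=\ell(Q)$. By (3.5) and (3.6), $h_Q\ge\ell/2$ on the segment from $Y_Q$ to $Y_R$. The $\ell/4$-neighborhood of this segment lies in $U_Q$, and $G\gtrsim\ell$ there. Interior estimates for $\nabla^2G$ give
$$|\nabla^2G|+|G_t|+\ell|\nabla G_t|\lesssim a(Q)/\ell$$
on the segment. Hence $|T_Q-T_R|+\ell|\nabla T_Q-\nabla T_R|\lesssim a(Q)\ell$ on $Q$.

For a child $R$ of a cube $Q\in\mathcal T$, put $e(R)=a(Q)$ if $R$ is linked to $Q$, and $e(R)=1$ otherwise. In both cases
$$\operatorname{dist}(z,P_Q)\le\operatorname{dist}(z,P_R)+Ce(R)\ell(R)\qquad(z\in R).$$
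Moreover $\sum e(R)^2\ell(R)^d\le C$, by (3.2), (3.3) and Step 4.

For $z\in Q\in\mathcal T$, iterate this inequality down the cubes containing $z$, stopping if we leave $\mathcal T$. The Cauchy–Schwarz inequality gives
$$\operatorname{dist}(z,P_Q)^2\lesssim\Big(\sum_{z\in R\subset Q}e(R)\ell(R)\Big)^2\lesssim\ell(Q)\sum_{z\in R\subset Q}e(R)^2\ell(R),$$
where $R$ ranges over children of cubes of $\mathcal T$. Therefore
$$\sum_{Q\in\mathcal T}\ell(Q)^{-2}\int_Q\operatorname{dist}(\cdot,P_Q)^2\,d\sigma\lesssim\sum_Re(R)^2\ell(R)^d\sum_{Q\supset R}\frac{\ell(R)}{\ell(Q)}\le C.\tag{3.8}$$

For $y\in F$ and $\rho\le c$, the set $\Sigma\cap B(y,\rho)$ lies in a cube $Q$ of side comparable to $\rho$ from one of boundedly many dyadic systems. Then $\beta(y,\rho)^2\lesssim\ell(Q)^{-d-2}\int_Q\operatorname{dist}(\cdot,P_Q)^2d\sigma$. For $c<\rho\le1$ we use $\beta\le C$. Summing (3.8) over the systems completes the proof. ∎

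## 4. A local corona decomposition

**Lemma 5.** *Let $F\subset\Sigma$ be compact and nonempty, with $\operatorname{diam}F\le N$ and $J(\cdot,1)\le N$ on $F$. Then $F$ lies in a UR set $\Sigma'$ whose constants depend only on $n,M,N$.*

*Moreover, given $\varepsilon\in(0,1)$ and a dyadic $\rho_0\le1$, the cubes of $\Sigma'$ that meet $F$ and have side at most $\rho_0$ split into bad cubes and trees with the following properties. The bad cubes and the tops have total mass at most $C(N,\varepsilon)$. Each tree $S$ has an $(\varepsilon,b)$-regular graph $\Gamma_S$, with $b=b(N,\varepsilon)$, such that*
$$|\delta-\operatorname{dist}(\cdot,\Gamma_S)|\le\varepsilon\ell(Q)\quad\text{on }B(x_Q,\ell(Q)/\varepsilon),\qquad Q\in S.\tag{4.1}$$

*Proof.* Let $D=\operatorname{dist}(\cdot,F)$. Partition $\Sigma\setminus F$ into the maximal cubes $R$ with $\operatorname{dist}(R,F)\ge10\ell(R)$. Let $R'$ be the intersection of $\overline B(x_R,c_0\ell(R)/4)$ with a plane through $x_R$. Put $\Sigma'=F\cup\bigcup R'$.

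This set is closed. We have $\mathcal H^d(R')\approx\sigma(R)$, and $9\ell(R)\le D\le24\ell(R)$ on $R\cup R'$. Each $R'$ is at distance at least $c_0\ell(R)/2$ from the rest of $\Sigma'$.

If $y\in F$ and one of $R,R'$ meets $B(y,\rho)$, then both lie in $B(y,2\rho)$. This gives the ADR bounds for $\Sigma'$ at points of $F$. For $z\in\Sigma'\setminus F$, a ball $B(z,\rho)$ with $\rho<cD(z)$ meets only one piece $R'$. A ball with $\rho\ge2D(z)$ is comparable to balls centered on $F$, and intermediate radii follow by monotonicity. So $\Sigma'$ is ADR.

Let $\beta'$ denote the flatness numbers of $\Sigma'$. Let $z\in\Sigma'$, and let $y\in F$ be a nearest point to $z$. For $\rho<cD(z)$ we have $\beta'(z,\rho)=0$. For $\rho\ge cD(z)$, comparing each $R'$ with $R$ gives
$$\beta'(z,\rho)^2\lesssim\beta(y,C\rho)^2+\rho^{-d-2}\int_{B(z,C\rho)\cap\{D\le C\rho\}}D^2\,d\sigma .$$

Integrate this against $d\rho/\rho$ over $cD(z)\le\rho\le r$, and then over $z\in\Sigma'\cap B(x,r)$. For each $z$, the first term gives at most $C\big(N+1+\log^+\frac r{1+D(z)}\big)$. Since $\operatorname{diam}F\le N$, the integral of this over $z$ is at most $C_Nr^d$. By Fubini's theorem, the second term gives at most
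$$C\int_{B(x,Cr)\setminus F}D^2\int_{D/C}^\infty\rho^{-3}\,d\rho\,d\sigma\le Cr^d .$$
Hence $\Sigma'$ is UR.

Apply the bilateral corona decomposition to $\Sigma'$ with parameter $\varepsilon/10$. Keep only the cubes that meet $F$ and have side at most $\rho_0$. Declare also bad each cube $Q$ for which some point of $(\Sigma\cup\Sigma')\cap B(x_Q,10\ell(Q)/\varepsilon)$ is farther than $\varepsilon\ell(Q)/10$ from $\Sigma$ or from $\Sigma'$. These cubes have bounded mass by Lemma 3.

Split what remains of each tree into maximal trees. Each new top is an old top, a cube of side $\rho_0$, or a child of a bad cube. So the mass bound holds. For $Q$ in a tree, $\Sigma$ and $\Gamma_S$ both pass near $Q$ and are within $\varepsilon\ell(Q)$ of each other in $B(x_Q,5\ell(Q)/\varepsilon)$. This gives (4.1). ∎

## 5. From Brownian paths to accessibility

**Proposition 6.** *Let $F\subset\Sigma\cap\overline B(X,\Lambda)$ be compact. Suppose that $J(y,1)\le\Lambda$ and $\omega(B(y,\rho))\le\Lambda\rho^d$ for all $y\in F$ and $\rho>0$. Then for each $\eta>0$ there is $N=N(\Lambda,\eta)$ with $\omega(F\setminus\mathrm{Acc}_N(X))\le\eta$.*

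We need two deterministic lemmas. The first pushes points away from flat parts of $\Sigma$. Call a pair $(Y,\rho)$ *flat* if some affine $f$ with $|\nabla f|=1$ satisfies $\big|\delta-|f|\big|\le\rho/(12n)$ on $B(Y,5n\rho)$.

**Lemma 7.** *There is a continuous map $\Phi:(\mathbb R^{n+1}\setminus\Sigma)\times(0,\infty)\to\mathbb R^{n+1}$ that preserves the time coordinate and satisfies:*

1. *$\|\Phi(Y,h)-Y\|\le16nh$, and $\Phi(Y,h)=Y$ if $\delta(Y)\ge16h$;*
2. *if $(Y,\rho)$ is flat for every dyadic $\rho\in(\delta(Y)/4,4h)$, then $\delta(\Phi(Y,h))\ge h$.*

*Proof.* Let $de$ be normalized measure on the unit sphere of $\mathbb R^n$, and put
$$v_\rho(\xi,t)=4n\int\delta(\xi+\tfrac12\rho e,t)\,e\,de .$$
Since $\delta$ is 1-Lipschitz, $|v_\rho|\le2n\rho$. Take a continuous $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Starting from $Y$, apply the maps
$$Y'\mapsto Y'+\chi(\rho/h)\,\chi(\delta(Y')/\rho)\,(v_\rho(Y'),0)$$
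for all dyadic $\rho$, in increasing order. Only the steps with $\delta(Y)/4<\rho<4h$ can move the point. So the result $\Phi(Y,h)$ is continuous and satisfies (1).

Assume the hypothesis of (2). Let $Y'$ be the position just before step $\rho<4h$, so that $\|Y'-Y\|\le2n\rho$. Suppose that $\rho\le\delta(Y')<4\rho$. Then $\rho>\delta(Y)/4$, so $(Y,\rho)$ is flat. Choose the sign of $f$ so that $f(Y')>0$. Then $f>0$ on the sphere that defines $v_\rho(Y')$, and hence $|v_\rho(Y')-2\rho\nabla f|\le\rho/3$. For $0\le\theta\le1$ it follows that
$$\delta\big(Y'+\theta(v_\rho(Y'),0)\big)\ge\delta(Y')+2\theta\rho-\rho/2 .$$

Thus, for $\rho\le3h$, if $\delta\ge\rho$ before step $\rho$, then $\delta\ge2\rho$ after it. The first inequality holds for all small $\rho$. By induction, it holds before the step with $3h<\rho\le6h$. That step leaves $\delta\ge\rho/2>h$, and later steps do nothing. ∎

The second lemma controls the speed of a curve.

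**Lemma 8.** *Let $0<\kappa<1/2$ and $y\in\Sigma$. Let $\zeta$ be a curve on $[t(y),t(X)-\kappa^2]$ that starts at $y$, ends in $\overline B(X,1/2)$, and satisfies*
$$\delta(\zeta(s))\ge\kappa\operatorname{diam}\zeta[t(y),s]\quad\text{for all }s.$$
*Then $y\in\mathrm{Acc}_N(X)$ with $N=N(n,\kappa)$.*

*Proof.* We may assume $t(y)=0$. Constants depend on $\kappa$. Put $s_0=t(X)-\kappa^2$, and define recursively
$$Y_j=\zeta(s_j),\qquad r_j=\tfrac\kappa{10}\operatorname{diam}\zeta[0,s_j],\qquad s_{j+1}=\min\{s:\|\zeta(s)-Y_j\|\le r_j\}.$$
Since $\delta(Y_j)\ge10r_j$, we have $0<s_{j+1}<s_j$. Also $\|Y_i-Y_j\|\ge r_j$ for $i>j$, with equality for $i=j+1$.

The $r_j$ are nonincreasing. The points $Y_i$ with $i\ge j$ and $r_i\ge r_j/2$ are $r_j/2$-separated and lie in a set of diameter $10r_j/\kappa$, so there are boundedly many of them. Hence $\sum_{i\ge j}r_i^2\le Cr_j^2$, and $Y_j\to y$.

Put $s_j'=s_j+c\sum_{i\ge j}r_i^2$, with $c$ so small that $s_j'-s_j\le\kappa^2r_j^2$. Let $\gamma$ be the piecewise linear curve from $y$ to $X$ whose spatial position at time $s_j'$ is that of $Y_j$.

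For $s\in[s_{j+1}',s_j']$ we have $\gamma(s)\in\overline B(Y_j,r_j)$ and $s\le Cr_j^2$, and the spatial speed is at most $1/(cr_j)$. So $\delta(\gamma(s))\ge9r_j\gtrsim s^{1/2}$, and the speed is at most $Cs^{-1/2}$. The same bounds hold on the last segment, which lies in $\overline B(X,1/2)$ and lasts at least $\kappa^2/2$. Integrating the speed gives (1.2). ∎

*Proof of Proposition 6.* We discard three events, each of $\mathbb P^X$-probability at most $\eta/3$.

*First event.* The path enters $\{\operatorname{dist}(\cdot,F)\ge A\delta\}$ before time $\tau$, and ends in $F$. By (2.1), applied at the first entry, this has probability at most $CA^{-\alpha}$. Fix $A\ge1$ accordingly.

Apply Lemma 5 with $\rho_0=1$, and put $B_Q=\overline B(x_Q,5A\ell(Q))$. We take $\varepsilon$ small in terms of $A$ and $n$. Since $\Gamma_S$ has Lipschitz constant at most $\varepsilon$, (4.1) then shows that $(Y,\ell(Q))$ is flat whenever $Q$ belongs to a tree and $Y\in B_Q$.

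*Second event.* For some bad cube $Q$, the path visits $B_Q$, and the rest of the path after the first visit has diameter greater than $A'\ell(Q)$. By (2.2) and the upper density bound, $B_Q$ is visited with probability at most $C\ell(Q)^d$. On $B_Q$ we have $\delta\le6A\ell(Q)$. By (2.1) and the strong Markov property, the event has probability at most
$$C(A/A')^\alpha\sum_{Q\text{ bad}}\ell(Q)^d .$$
This is at most $\eta/3$ for large $A'$.

*Third event.* The whole path has diameter greater than $A'$, or it leaves $B(X,1/2)$ by time $\kappa^2$. We fix $A'$ large, and then $\kappa\le1/(32(A'+n))$ small, so that this has probability at most $\eta/3$.

Now take a path outside these three events that ends at $y\in F$. Parametrize it by the time coordinate, as a curve $\zeta$ on $[t(y),t(X)-\kappa^2]$. Put
$$h(s)=\frac{\operatorname{diam}\zeta[t(y),s]}{32A'}\le\frac1{32}.$$

Let $s>t(y)$, and let $\rho\in(\delta(\zeta(s))/4,4h(s))$ be dyadic. Since the first event does not occur, $\operatorname{dist}(\zeta(s),F)<4A\rho$. So $\zeta(s)\in B_Q$ for some cube $Q$ of side $\rho$ that meets $F$. If $Q$ were bad, then, since the second event does not occur, we would have $32A'h(s)\le A'\rho<4A'h(s)$. This is impossible. Hence $(\zeta(s),\rho)$ is flat.

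By Lemma 7, the curve $\tilde\zeta(s)=\Phi(\zeta(s),h(s))$, extended by $\tilde\zeta(t(y))=y$, has the same endpoints as $\zeta$. It satisfies
$$\delta(\tilde\zeta(s))\ge h(s),\qquad\operatorname{diam}\tilde\zeta[t(y),s]\le32(A'+n)h(s).$$
Lemma 8 now gives $y\in\mathrm{Acc}_N(X)$. ∎

## 6. Accessible flat sets carry caloric measure

**Proposition 9.** *If $F\subset\mathrm{Acc}_N^*(X)$ is compact and $\sigma(F)\ge\eta>0$, then $\omega(F)\ge c(N,\eta)>0$.*

We will raise the corona graphs above $\Sigma$, an idea from [B2]. The next lemma shows that the raised graphs remain regular.

**Lemma 10.** *Let $H(\xi',t)>0$ be bounded and 2-Lipschitz in the parabolic metric, and suppose that $H^2$ is 1-Lipschitz in $t$. Then $\|D_t^{1/2}H\|_{\mathrm{BMO}}\le C$.*

*Proof.* Fix $\xi'$. If $H(t)\ge H(s)$, then $H(t)-H(s)\le\min\{H(t),|t-s|/H(t)\}$. Integrating first in $s$ and using symmetry, we get, for each interval $I$,
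$$\int_I\int_I\frac{|H(t)-H(s)|^2}{|t-s|^2}\,ds\,dt\le8|I|.$$

Take a parabolic ball of radius $r$ with time interval $I$. Let $H_0$ be $H$ minus its value at the center. Let $\varphi(t)$ be a standard cutoff, equal to $1$ on $2I$ and supported in $3I$. For each $\xi'$ occurring in the ball, $|H_0|\le Cr$ on $4I$. The last display and Plancherel's theorem then give $\int|D_t^{1/2}(\varphi H_0)|^2dt\le Cr^2$.

On the ball, $D_t^{1/2}((1-\varphi)H_0)$ is a constant multiple of $\int(1-\varphi(s))H_0(\xi',s)|t-s|^{-3/2}ds$. By the Lipschitz bound, its oscillation on the ball is at most $C$. ∎

*Proof of Proposition 9.* Let $O\supset F$ be open. Put $u(Y)=\omega^Y(O)$ in $\Omega$ and $u=0$ off $\overline\Omega$. By outer regularity it suffices to prove $u(X)\ge c$.

For each $y\in F$ fix a curve $\gamma$ as in (1.2), and write $p_y(\rho)=\gamma(t(y)+\rho^2)$. Fix a dyadic $\rho_0\in(\frac1{4N},\frac1{2N}]$. By (2.3) and (2.1), for $\rho\le\rho_0$,
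$$u(p_y(\rho_0))\le C_Nu(X),\qquad u(p_y(\rho/2))\le C_Nu(p_y(\rho)),\qquad\lim_{\rho\to0}u(p_y(\rho))=1.\tag{6.1}$$
Apply Lemma 5 with this $\rho_0$, and with $\varepsilon$ small in terms of $N$.

*Claim. For each $\eta'>0$ there is $T'=T'(N,\eta')\ge1$ with the following property. Every tree $S$ has an exceptional set of $\mathcal H^d$ measure at most $C_N\eta'\ell(Q_S)^d$ such that, for all other $y\in F$,*
$$u(p_y(\ell(Q)))\le T'\,u(p_y(\ell(Q_S)))\qquad\text{whenever }y\in Q\in S.\tag{6.2}$$

Assume the claim. By the mass bound and Chebyshev's inequality, outside a set of measure $\eta/3$, each point of $F$ lies in at most $N_1=N_1(N,\eta)$ bad cubes and tops. For small $\eta'$, the exceptional sets have total measure at most $\eta/3$. Take $y\in F$ outside all these sets. The cubes containing $y$ form at most $N_1$ consecutive blocks, each either a bad cube or a part of one tree. So (6.1) and (6.2) give
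$$u(p_y(2^{-k}\rho_0))\le(C_NT')^{N_1+1}u(X)\quad\text{for all }k.$$
Letting $k\to\infty$ proves the proposition.

*Proof of the claim.* Write $\Gamma_S=\{\xi_n=\psi\}$ and $h=\xi_n-\psi\circ\pi$. Then $\operatorname{dist}(\cdot,\Gamma_S)\le|h|\le(1+\varepsilon)\operatorname{dist}(\cdot,\Gamma_S)$.

If $y\in F\cap Q$ and $Q\in S$, then (1.2) and (4.1) give $|h(p_y(\rho))|\ge\rho/(2N)$ for $\ell(Q)\le\rho\le\ell(Q_S)$. So this part of the curve stays on one side of $\Gamma_S$. By symmetry it suffices to treat the set $F^+$ of those $y\in F\cap Q_S$ with $h(p_y(\ell(Q_S)))>0$.

For $Q\in S$ put $W_Q=B(x_Q,100N\ell(Q))\cap\{h\ge\ell(Q)/(2N)\}$. Join two points of $W_Q$ by the curve that is linear in the coordinates $(\xi',t,h)$. Then (4.1) and (2.3) give
$$u(Y)\le C_Nu(Y')\qquad\text{if }Y,Y'\in W_Q\text{ and }t(Y')\ge t(Y)+\ell(Q)^2.\tag{6.3}$$

Let $m\ge2$ and $T$ be large, to be chosen. For cubes of side greater than $2^{-m}\ell(Q_S)$, (6.2) follows from (6.1). So fix $R\in S$ of side $2^{-m}\ell(Q_S)$. Define $X_R$ by
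$$\pi X_R=\pi x_R+(0,9\ell(R)^2),\qquad h(X_R)=20\ell(R).$$
For $y\in F^+\cap R$, (6.3) and (6.1) give
$$u(X_R)\le C_Nu(p_y(4\ell(R)))\le C_{N,m}\,u(p_y(\ell(Q_S))).$$
Consider the cubes $Q\in S$ contained in $R$ for which some $y\in F^+\cap Q$ has $u(p_y(\ell(Q)))>Tu(X_R)$. It suffices to show that their union has measure at most $\eta'\ell(R)^d$.

Suppose not. By the Vitali covering lemma there are finitely many such cubes $Q_i$, with sides $\ell_i$ and corresponding points $y_i$, such that the balls $B(y_i,20\ell_i)$ are disjoint and $\sum\ell_i^d\gtrsim\eta'\ell(R)^d$. Write $\pi y_i=(\xi_i',t_i)$. Since $|h(y_i)|\le2\varepsilon\ell_i$, we have $\|\pi y_i-\pi y_j\|\ge10\max(\ell_i,\ell_j)$ for $i\ne j$. Put
$$H(\xi',t)=\min\Big\{2\ell(Q_S),\ \min_i\big(|\xi'-\xi_i'|^2+|t-t_i|+\ell_i^2\big)^{1/2}\Big\},\qquad V=\{h>H\circ\pi\}.$$
By Lemma 10, $\partial V$ is a $(3,b+C)$-regular graph. Since $H(\pi X_R)<4\ell(R)$, we have $X_R\in V$ and $\ell(R)\le\operatorname{dist}(X_R,\partial V)\le20\ell(R)$.

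Let $B=B(x_R,\ell(Q_S))$. We check that $\overline V\cap\overline B$ does not meet $\Sigma$. If $w$ is in this set, then $H(\pi w)\le h(w)<2\ell(Q_S)$. So for some $i$, both $\ell_i$ and $\|\pi w-\pi y_i\|$ are at most $h(w)$, and hence $\|w-y_i\|\le3h(w)$. Choose $Q\in S$ containing $Q_i$ with $\ell(Q)\le h(w)<2\ell(Q)$. Then (4.1) gives $\delta(w)\ge\ell(Q)/2>0$.

Let $E_i$ be the part of $\partial V$ lying over
$$\{|\xi'-\xi_i'|<\ell_i,\ \ 2\ell_i^2<t-t_i<3\ell_i^2\}.$$
These sets are disjoint, and $\ell_i\le H\le3\ell_i$ on the $i$th one. So $E_i\subset W_{Q_i}$, and (6.3) gives $u\ge C_N^{-1}u(p_{y_i}(\ell_i))$ on $E_i$. For $E=\bigcup E_i$ we obtain
$$\inf_Eu>C_N^{-1}Tu(X_R),\qquad|\pi E|\gtrsim\eta'\ell(R)^d .$$

The set $E$ lies in $B(X_R,C\ell(R))\cap\{t\le t(X_R)-\ell(R)^2\}$. By the Lewis–Murray theorem, $\omega_V^{X_R}(E)\ge c_2$, where $c_2=c_2(N,\eta')$ does not depend on $m$ or $T$. By (2.1) for $V$, the path from $X_R$ leaves $B$ before hitting $\partial V$ with probability at most $C2^{-m\alpha}$. Choose $m$ so that this is at most $c_2/2$. Since $u\ge0$ is caloric near $\overline V\cap\overline B$, optional stopping gives
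$$u(X_R)\ge\frac{c_2}2\inf_Eu>\frac{c_2T}{2C_N}\,u(X_R).$$
For $T=2C_N/c_2$ this is a contradiction. ∎

## 7. Proofs of the theorems

**Proof of Theorem 2.** Assume $\delta(X)=1$.

(i) On $K_\lambda$ we have $\sigma\le\lambda^{-1}\omega$. Remove from $K_\lambda$ the following three sets.

- The points outside $B(X,K)$. By (2.1), their $\omega$ measure is at most $CK^{-\alpha}$.
- The points $y$ with $\omega(B(y,\rho))>\Lambda\rho^d$ for some $\rho$. By the Vitali lemma, their $\sigma$ measure is at most $C/\Lambda$.
- The points $y\in B(X,K)$ with $\omega(B(y,\rho))<\rho^d/\Lambda$ for some $\rho\le1$. By the Vitali lemma applied to the balls $B(y,\rho/5)$, and by ADR, their $\omega$ measure is at most $CK^d/\Lambda$.

Choose $K$ large, and then $\Lambda\ge K$ large. By inner regularity there is a compact $F\subset K_\lambda$ that satisfies the hypotheses of Proposition 4, with $\sigma(K_\lambda\setminus F)\le\eta/3$.

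By that proposition and Chebyshev's inequality, there is a compact $F'\subset F$ with $\sigma(F\setminus F')\le\eta/3$ on which $J(\cdot,1)\le C(\lambda,\eta)$. Proposition 6 gives $N\ge C(\lambda,\eta)$ with $\omega(F'\setminus\mathrm{Acc}_N(X))\le\lambda\eta/3$. This proves (i).

(ii) Suppose $\sigma(\mathrm{Acc}_N^*(X)\setminus K_\lambda)>\eta$. Remove from this set a $\sigma$-null set carrying the singular part of $\omega$, and take a compact subset $F$ of the rest with $\sigma(F)\ge\eta$. Proposition 9 gives
$$c(N,\eta)\le\omega(F)\le\lambda\sigma(F)\le C\lambda N^{2d}.$$
This is false for small $\lambda$. The last assertion of the theorem follows from (i) and (ii) by letting $\eta\to0$. ∎

**Proof of Theorem 1.** The equivalence (a)⇔(b) is in [GH].

(a)⇒(c). Assume $\delta(X)=1$. By (2.1), $\omega(B(X,K))\ge1/2$ for a fixed $K$. Cover $\Sigma\cap B(X,K)$ by boundedly many balls of radius $1/4$ centered on $\Sigma$. Then (a) shows that $\omega\ll\sigma$ on $B(X,K)$ and that $\int_{B(X,K)}(k^X)^qd\sigma\le C$. Hölder's inequality gives
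$$\tfrac12\le C\lambda+C\sigma(K_\lambda)^{1-1/q}.$$
So $\sigma(K_\lambda)\ge c$ for a fixed small $\lambda$. Now apply Theorem 2(i) with $\eta=c/2$.

(c)⇒(a). Let $\Delta=\Sigma\cap B(X,2N^2\delta(X))$, which contains $\mathrm{Acc}_N^*(X)$. If $E\subset\Delta$ and $\sigma(\Delta\setminus E)\le\frac\theta2\delta(X)^d$, then $E$ contains a compact subset of $\mathrm{Acc}_N^*(X)$ of measure at least $\frac\theta3\delta(X)^d$. By Proposition 9, $\omega^X(E)\ge c$. The criterion of [GH] gives (a).

(d)⇒(c). By UR and Chebyshev's inequality, the part of $\mathrm{Acc}_N(X)$ where $J(\cdot,\delta(X))>N'$ has measure at most $C_N\delta(X)^d/N'$. So (c) holds with constants $N'$ and $\theta/2$, if $N'$ is large.

(c)⇒(d), given interior corkscrews. Only UR needs proof. Put $b(Q)=\beta(x_Q,3\ell(Q))^2$. Given a cube $R$, choose a corkscrew point $X$ for the ball $B(x_R,c\ell(R))$, with $c=c(N)$ so small that $\mathrm{Acc}_N(X)\subset R$. Then $\delta(X)\approx\ell(R)$. For $y\in\mathrm{Acc}_N^*(X)$,
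$$\sum_{Q:\,y\in Q\subset R}b(Q)\lesssim J(y,8\ell(R))\le C .$$
By (c), this bound holds on a fixed proportion of every cube $R$. The dyadic John–Nirenberg–Strömberg lemma [DS, Lemma IV.1.12] then gives $\sum_{Q\subset R}b(Q)\sigma(Q)\le C\sigma(R)$ for all $R$. Since $\beta(y,\rho)^2\lesssim b(Q)$ for $y\in Q$ and $\ell(Q)\le\rho\le2\ell(Q)$, the set $\Sigma$ is UR. ∎
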